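\documentclass[11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\bB}{{\mathbb B}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cf}{{\rm cf}}
\newcommand{\irr}{{\rm irr}}
\newcommand{\hd}{{\rm hd}}
\newcommand{\hL}{{\rm hL}}
\newcommand{\dens}{{\rm dens}}
\newcommand{\Ult}{{\rm Ult}}
\newcommand{\QED}{\hfill$\square$\medskip}
\newcommand{\Proof}{\noindent{\sc Proof}\hspace{0.2in}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{Claim}[theorem]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\theoremstyle{remark}
\newtheorem{conclusion}[theorem]{Conclusion}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\title{The spread of the square bounds the weight}
\author{Claude}
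\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove in ZFC that $w(K)\leq s(K\times K)^{++}$ for every infinite compact
Hausdorff space $K$. In particular
$|\bB|\leq s(\bB\circledast\bB)^{++}$ for every infinite Boolean algebra
$\bB$, and a compact space with hereditarily separable square has weight at
most $\omega_2$, however large the continuum is. By an example of Brech and
Koszmider the bound cannot be lowered. The same argument shows that every
Banach space $C(K)$ of density above $\omega_2$, and the square of every Banach
space of density above $\omega_2$, has an uncountable almost biorthogonal
system and an equivalent norm whose dual ball is not weak$^*$ separable.
\end{abstract}

\maketitle

\section{Introduction}
Every infinite Boolean algebra $\bB$ satisfies
\[\irr(\bB)\leq s(\bB\circledast\bB)\leq|\bB|\]
(see Monk \cite{M}), and one would like to know how far apart these cardinals
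can be. Ros{\l}anowski and Shelah \cite{RS} forced the first inequality to be
strict. They asked whether $|\bB|$, or even $s(\bB\circledast\bB)$, can exceed
$\irr(\bB)^+$. Brech and Koszmider \cite{BK} later forced a compact scattered
space of weight $\omega_2$ all of whose finite powers are hereditarily
separable. Its clopen algebra has size $\omega_2$, while the first two
cardinals above are countable. Whether such examples can be larger was left
open; see \cite[Question 2.5]{K}, the discussion following it, and the
introduction of \cite{HK}.

Here we show that they cannot. For every infinite compact space $K$,
\[w(K)\leq s(K\times K)^{++}.\]
Thus the gap in the second inequality is at most two cardinals, and the example
of \cite{BK} is extremal.

The classical bound is $w(K)\leq 2^{s(K)}$. Among the estimates which avoid
exponentiation, the closest to ours are $\hd(K)\leq s(K\times K)$, due to
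Juh\'asz and Szentmikl\'ossy \cite{JS}, and
$|\bB|\leq\irr(\bB)\cdot\hL(\bB)^+$, due to Todor\v{c}evi\'c \cite{T} and
extended to compact spaces by Hida \cite{H}. Neither controls the weight in
terms of discrete sets alone.

We do not obtain the bound with $\irr(\bB)$ in place of
$s(\bB\circledast\bB)$, nor with biorthogonal systems in place of almost
biorthogonal ones. These questions remain open (Problems \ref{pr1} and
\ref{pr2}).
\medskip

\noindent{\bf Content of the paper:}\qquad Section 2 contains three lemmas on
elementary submodels. In Section 3 we prove the main theorem, in a form which
covers compact spaces and Banach spaces at once. The inequalities for compact
spaces and Boolean algebras are derived in Section 4, and the applications to
Banach spaces in Section 5.
\medskip

\noindent{\bf Notation:}\qquad We work in ZFC. Compact spaces are Hausdorff and
Banach spaces are real.

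\begin{notation}
\begin{enumerate}
\item $\kappa,\lambda,\mu,\theta$ are infinite cardinals, and $\chi$ is a
regular cardinal so large that all objects under discussion belong to
$\cH(\chi)$.
\item $C(K)$ is the space of continuous real functions on $K$, ordered
pointwise. With the topology of pointwise convergence it is denoted by
$C_p(K)$.
\item $\Ult(\bB)$ is the Stone space of $\bB$. We identify $\bB$ with the clopen
algebra of $\Ult(\bB)$, and the free product $\bB\circledast\bB$ with the clopen
algebra of $\Ult(\bB)\times\Ult(\bB)$.
\end{enumerate}
\end{notation}

\noindent{\bf The invariants:}\qquad We write $w$, $\hd$, $\hL$ for weight,
hereditary density and hereditary Lindel\"of degree, and $\dens(X)$ for the norm
density of a Banach space $X$. The spread $s$ of a topological space is the
supremum of the sizes of its discrete subspaces.

A subset of a Boolean algebra is {\em ideal independent} if none of its members
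lies in the ideal generated by the others. It is {\em irredundant} if none lies
in the subalgebra generated by the others. The suprema of the sizes of such sets
are $s(\bB)$ and $\irr(\bB)$. For infinite $\bB$ we have
$s(\Ult(\bB))=s(\bB)\leq\irr(\bB)$ and $w(\Ult(\bB))=|\bB|$; see \cite{M}.

\section{Fibres over elementary submodels}
In this section we fix the setting and prepare the tools. The important one is
Lemma \ref{gap}. It moves two points which agree on one model to two points
which agree on a larger one, without changing what a given small model sees.

\begin{definition}
\label{system}
\begin{enumerate}
\item {\em A function system} is a pair $(K,E)$ of one of two kinds:
\begin{enumerate}
\item[(a)] $K$ is a compact space and $E=C(K)$;
\item[(b)] $K$ is the dual unit ball of a Banach space $X$ with the weak$^*$
topology, and $E$ consists of the functions $p\mapsto p(x)+r$, where $x\in X$
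and $r\in\bR$.
\end{enumerate}
\item For a set $M$ and $p,q\in K$ we write $p\equiv_M q$ if $f(p)=f(q)$ for all
$f\in E\cap M$. The compact set $[p]_M=\{q\in K:q\equiv_M p\}$ is {\em the fibre
of $p$ over $M$}.
\end{enumerate}
\end{definition}

In both cases $E$ is a linear subspace of $C(K)$ which contains the constants
and separates points. If $A\subseteq E$ separates points, then $K$ embeds in
$\bR^A$. Hence, if $|A|\leq\theta<w(K)$, there are distinct $p,q\in K$ with
$p\equiv_A q$.

In the next lemma neither $f$ nor $p$ has to belong to $M$.

\begin{lemma}
\label{minorant}
Let $(K,E)$ be a function system and $(K,E)\in M\prec\cH(\chi)$. Suppose that
$f\in E$, $p\in K$, $r\in\bR$, and $f>r$ on $[p]_M$. Then there is $u\in E\cap M$
such that $u\leq f$ and $u(p)>r$.
\end{lemma}

\Proof By compactness there are $g_1,\ldots,g_n\in E\cap M$ such that, writing
$G=(g_1,\ldots,g_n):K\longrightarrow\bR^n$, we have $f(x)>r$ whenever
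$G(x)=G(p)$. For $y\in G[K]$ put
\[\varphi(y)=\min\{f(x):G(x)=y\}.\]
This is a bounded lower semicontinuous function on the compact set $G[K]$, and
$\varphi(G(p))>r$. It is the supremum of its continuous minorants. In case (b)
both $G[K]$ and $\varphi$ are convex, so $\varphi$ is even the supremum of its
affine minorants.

Choose such a minorant whose value at $G(p)$ exceeds $r$. Lower it by a small
constant and approximate it uniformly on $G[K]$. We get a polynomial $P$ with
rational coefficients, of degree at most one in case (b), such that
$P\leq\varphi$ on $G[K]$ and $P(G(p))>r$. Then $u=P\circ G$ belongs to $E\cap M$
and is as required. \QED

\begin{notation}
\label{chain}
Until the end of Section 3, $\mu$ is a regular uncountable cardinal,
$\theta=\mu^+$, $\lambda=\mu^{++}$, and $(K,E)$ is a function system with
$w(K)\geq\lambda$. We fix an increasing continuous sequence
$\bar M=\langle M_\xi:\xi<\lambda\rangle$ of elementary submodels of $\cH(\chi)$
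such that
\[(K,E)\in M_0,\qquad \theta+1\subseteq M_0,\qquad |M_\xi|=\theta,\qquad
M_\xi\in M_{\xi+1}.\]
Note that $A\in M_\xi$ and $|A|\leq\theta$ imply $A\subseteq M_\xi$.
\end{notation}

The following covering fact is standard.

\begin{lemma}
\label{cover}
Let $\delta<\lambda$ have cofinality $\mu$. Every subset of $M_\delta$ of size
less than $\mu$ is contained in an element of $M_\delta$ of size less than $\mu$.
\end{lemma}

\Proof Each ordinal below $\mu^+$ is the union of a nondecreasing
$\mu$--sequence of sets of size less than $\mu$. As $\mu$ is regular, it follows
that $([\mu^+]^{<\mu},\subseteq)$ has a cofinal subfamily of size $\theta$. The
given set is contained in $M_\xi$ for some $\xi<\delta$. Since
$M_\xi\in M_\delta$ and $|M_\xi|=\mu^+$, some cofinal subfamily of
$[M_\xi]^{<\mu}$ of size $\theta$ is an element, and hence a subset, of
$M_\delta$. \QED

\begin{lemma}
\label{gap}
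Suppose that $(K,E),\bar M\in N\prec\cH(\chi)$, that $\eta\in N\cap\lambda$ is a
limit ordinal, and that $\xi=\sup(N\cap\eta)$. If $p\equiv_{M_\xi}p'$, then there
are $q,q'\in K$ such that
\[q\equiv_N p,\qquad q'\equiv_N p'\qquad\mbox{and}\qquad q\equiv_{M_\eta}q'.\]
\end{lemma}

\Proof For $\gamma<\lambda$ let
$R_\gamma=\{(x,y)\in K\times K:x\equiv_{M_\gamma}y\}$. These sets are closed and
decreasing, and $R_\eta=\bigcap_{\gamma<\eta}R_\gamma$. Suppose toward a
contradiction that $[p]_N\times[p']_N$ is disjoint from $R_\eta$.

The family of closed subsets of $K$ which belong to $N$ and contain $p$ is closed
under finite intersections. Its intersection is included in $[p]_N$, because it
has among its members the sets $g^{-1}[I]$, where $g\in E\cap N$ and $I$ is a
closed rational interval around $g(p)$. The same applies to $p'$. So by
compactness there are closed sets $F,F'\in N$ with $p\in F$, $p'\in F'$ and
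$(F\times F')\cap R_\eta=\emptyset$.

By compactness again, $(F\times F')\cap R_\gamma=\emptyset$ for some
$\gamma<\eta$. By elementarity we may take $\gamma\in N$, so $\gamma\leq\xi$. But
$(p,p')\in(F\times F')\cap R_\xi$ and $R_\xi\subseteq R_\gamma$, a
contradiction. \QED

\section{Skew systems}
The aim of this section is to construct the following configuration, from which
all our inequalities will be read off.

\begin{definition}
\label{skew}
\begin{enumerate}
\item {\em A skew system of length $\mu$} is a sequence
$\langle(u_i,f_i,p_i,q_i):i<\mu\rangle$, where $u_i,f_i\in E$ and $p_i,q_i\in K$,
such that
\begin{enumerate}
\item[$(\alpha)$] $u_i\leq f_i$ and $u_i(p_i)>f_i(q_i)$ for all $i<\mu$,
\item[$(\beta)$] $u_j(p_i)\leq f_j(q_i)$ for all distinct $i,j<\mu$.
\end{enumerate}
\item {\em A frame for} $f\in E$ is a tuple $(u,v,p,p')$, where $u,v\in E$ and
$p,p'\in K$, such that
\[u\leq f\leq v\qquad\mbox{and}\qquad u(p)>v(p').\]
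\end{enumerate}
\end{definition}

We first try to build a skew system with $u_i=f_i$ and record the obstruction.
The use of pressing down here is modelled on the proof of the inequality of
Todor\v{c}evi\'c and Hida quoted in the introduction (\cite{T},
\cite[\S1]{H}).

\begin{proposition}
\label{dichotomy}
Either there is a skew system of length $\mu$, or there are $\delta<\lambda$ and
$f^*\in E$ such that
\begin{enumerate}
\item[(i)] $\cf(\delta)=\mu$, and $\xi+\theta<\delta$ for all $\xi<\delta$,
\item[(ii)] for every $\xi<\delta$ there is a frame $(u,v,p,p')$ for $f^*$ with
$u,v\in M_\delta$ and $p\equiv_{M_\xi}p'$.
\end{enumerate}
\end{proposition}

\Proof Assume that the second alternative fails. The set $S$ of all
$\delta<\lambda$ satisfying (i) is stationary. For $\delta\in S$, use
$w(K)>\theta$ and $M_\delta\in M_{\delta+1}$ to choose $x_\delta,y_\delta\in K$
and $g_\delta\in E\cap M_{\delta+1}$ such that
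\[x_\delta\equiv_{M_\delta}y_\delta\qquad\mbox{and}\qquad
g_\delta(x_\delta)>g_\delta(y_\delta).\]
Some $\xi<\delta$ witnesses that (ii) fails for $\delta$ and $g_\delta$. By
Fodor's lemma there are $\xi^*$ and an increasing sequence
$\langle\delta_i:i<\mu\rangle$ in $S$, above $\xi^*$, such that $\xi^*$ is a
witness for every $\delta_i$. Put $f_i=g_{\delta_i}$.

\begin{claim}
\label{move}
If $x\equiv_{M_{\xi^*}}y$ and $j<\mu$, then there are
$x'\in[x]_{M_{\delta_j}}$ and $y'\in[y]_{M_{\delta_j}}$ with
$f_j(x')\leq f_j(y')$.
\end{claim}

\noindent{\em Proof of the claim:}\qquad Otherwise, by compactness, there is a
real $r$ such that $f_j>r$ on the first fibre and $f_j<r$ on the second. Lemma
\ref{minorant}, applied to $f_j$ and to $-f_j$, gives
$u,v\in E\cap M_{\delta_j}$ with $u\leq f_j\leq v$ and $u(x)>r>v(y)$. The frame
$(u,v,x,y)$ contradicts the choice of $\xi^*$.
\medskip

Fix $i<\mu$. By induction on $j\in[i,\mu)$ we choose $x^j,y^j\in K$ so that the
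compact sets
\[C_j=[x^j]_{M_{\delta_j+1}}\times[y^j]_{M_{\delta_j+1}}\]
decrease, and $f_j(x^j)\leq f_j(y^j)$ for $j>i$. Start with
$(x^i,y^i)=(x_{\delta_i},y_{\delta_i})$. At a stage $j>i$ take any
$(x,y)\in\bigcap_{i\leq k<j}C_k$. Since $(x,y)\in C_i$, we have
$x\equiv_{M_{\delta_i}}y$, so Claim \ref{move} applies. Let $(x^j,y^j)$ be the
pair it gives. For $i\leq k<j$ we have $\delta_k+1\leq\delta_j$, and therefore
$C_j\subseteq C_k$.

Finally choose $(p_i,q_i)\in\bigcap_{i\leq j<\mu}C_j$. As
$f_j\in M_{\delta_j+1}$, we get $f_i(p_i)>f_i(q_i)$, and
$f_j(p_i)\leq f_j(q_i)$ for $j>i$. If $j<i$, then $f_j\in M_{\delta_i}$ and so
$f_j(p_i)=f_j(q_i)$. Thus $\langle(f_i,f_i,p_i,q_i):i<\mu\rangle$ is a skew
system. \QED

We now turn the obstruction itself into a skew system. The points $p_i,q_i$ will
agree on one small model $N$. Then a later function $f_j$ is large at $q_i$ as
soon as it has a minorant in $N$ which is large at $p_i$.

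The functions $f_j$ will be reflections of $\pm f^*$ into $M_\delta$. We cannot
reflect the list of values of $f^*$ at the earlier points, since this list need
not belong to $M_\delta$. The following property can be reflected, because it
mentions no such list.

\begin{definition}
Let $Z\subseteq K$ and $Y\subseteq E$. A triple $u\leq f\leq v$ of members of $E$
is {\em $(Z,Y)$--anchored} if for every $z\in Z$ and $\varepsilon>0$ there are
$u',v'\in Y$ such that
\[u'\leq f\leq v',\qquad u'(z)>u(z)-\varepsilon\qquad\mbox{and}\qquad
v'(z)<v(z)+\varepsilon.\]
\end{definition}

\begin{theorem}
\label{main}
Let $\mu$ be a regular uncountable cardinal and let $(K,E)$ be a function system
with $w(K)\geq\mu^{++}$. Then $(K,E)$ has a skew system of length $\mu$.
\end{theorem}

\Proof We may assume that $\delta$ and $f^*$ are as in Proposition
\ref{dichotomy}. Fix an increasing sequence $\langle\xi_\nu:\nu<\mu\rangle$
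cofinal in $\delta$. For $\nu<\mu$ choose a frame
$(u^*_\nu,v^*_\nu,x_\nu,y_\nu)$ for $f^*$ such that
\[u^*_\nu,v^*_\nu\in M_\delta\qquad\mbox{and}\qquad
x_\nu\equiv_{M_{\xi_\nu}}y_\nu.\]
Take $N\prec\cH(\chi)$ of size $\mu$ such that $\mu+1\subseteq N$ and
\[(K,E),\ \bar M,\ \delta,\
\langle(\xi_\nu,u^*_\nu,v^*_\nu):\nu<\mu\rangle\in N.\]

\begin{claim}
\label{reflect}
Let $Z\in M_\delta$ be a subset of $K$ of size less than $\mu$. Then there is
$Y\in M_\delta$ such that $Y\subseteq E\cap N$ and
\begin{enumerate}
\item[$(\boxtimes)$] for every $A\subseteq E$ of size at most $\theta$ there are
$f\in E$ and a frame $(u,v,p,p')$ for $f$ such that $p\equiv_A p'$ and the triple
$u\leq f\leq v$ is $(Z,Y)$--anchored.
\end{enumerate}
\end{claim}

\noindent{\em Proof of the claim:}\qquad The supremum or infimum of a set of
reals is that of a countable subset. Since $|Z|<\mu$ and $\mu$ is regular and
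uncountable, there is $\nu_0<\mu$ such that for all $z\in Z$
\[\sup_{\nu<\mu}u^*_\nu(z)=\sup_{\nu<\nu_0}u^*_\nu(z)\qquad\mbox{and}\qquad
\inf_{\nu<\mu}v^*_\nu(z)=\inf_{\nu<\nu_0}v^*_\nu(z).\]
The set $Y_0=\{u^*_\nu,v^*_\nu:\nu<\nu_0\}$ belongs to $N$, because
$\nu_0\in N$. By Lemma \ref{cover} there is $Y\in M_\delta$ with
$Y_0\subseteq Y\subseteq E$ and $|Y|<\mu$. The parameters $M_\delta,Y_0,E,\mu$ of
this statement are in $N$, so we may take $Y\in N$. Then $Y\subseteq N$. By the
choice of $\nu_0$, the triple $u^*_\nu\leq f^*\leq v^*_\nu$ is $(Z,Y)$--anchored
for {\em every} $\nu<\mu$.

The parameters $K,E,Z,Y,\theta$ of $(\boxtimes)$ are in $M_\delta$. So if
$(\boxtimes)$ fails, it has a counterexample $A\in M_\delta$. For some $\nu<\mu$
we have $A\in M_{\xi_\nu}$, and hence $A\subseteq M_{\xi_\nu}$. But then $f^*$
and its frame $(u^*_\nu,v^*_\nu,x_\nu,y_\nu)$ show that $A$ is not a
counterexample. This proves the claim.
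\medskip

By induction on $j<\mu$ we choose $u_j,f_j\in E$ and $p_j,q_j\in K$ so that
\begin{enumerate}
\item[(a)] $u_j\leq f_j$ and $u_j(p_j)>f_j(q_j)$,
\item[(b)] $p_j\in M_\delta$ and $q_j\equiv_N p_j$,
\item[(c)] $f_i(p_j)=f_i(q_j)$ for all $i<j$,
\item[(d)] for all $i<j$ and $\varepsilon>0$ there is $u'\in E\cap N$ such that
$u'\leq f_j$ and $u'(p_i)>u_j(p_i)-\varepsilon$.
\end{enumerate}

Suppose that we have arrived at stage $j$. By (b) and Lemma \ref{cover} there is
$Z\in M_\delta$ with $\{p_i:i<j\}\subseteq Z\subseteq K$ and $|Z|<\mu$. Let $Y$ be
given by Claim \ref{reflect}, and pick $\nu<\mu$ with $Z,Y\in M_{\xi_\nu}$. The
ordinal $\eta=\xi_\nu+\theta$ belongs to $N$, has cofinality $\theta$, and is
below $\delta$ by \ref{dichotomy}(i).

Take $N_j\prec\cH(\chi)$ of size $\mu$ with $N\cup\{f_i:i<j\}\subseteq N_j$, and
let $\xi=\sup(N_j\cap\eta)$. Since $\cf(\eta)>\mu$, we have
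\[\xi_\nu\leq\xi<\eta.\]
Apply $(\boxtimes)$ to $A=E\cap M_\xi$. As $A,Z,Y\in M_{\xi+1}$, we find
witnesses $f,u,v,p,p'$ in $M_{\xi+1}\subseteq M_\eta$. Thus $p\equiv_{M_\xi}p'$,
$u(p)>v(p')$, and $u\leq f\leq v$ is $(Z,Y)$--anchored.

Lemma \ref{gap}, applied to $N_j$, gives $q\equiv_{N_j}p$ and
$q'\equiv_{N_j}p'$ with $q\equiv_{M_\eta}q'$. In particular $f(q)=f(q')$. Since
$u(p)>v(p')$, at least one of the inequalities $u(p)>f(q)$ and $f(q')>v(p')$
holds. We put
\[(u_j,f_j,p_j,q_j)=\left\{\begin{array}{ll}
(u,f,p,q)&\mbox{if }u(p)>f(q),\\
(-v,-f,p',q')&\mbox{otherwise.}
\end{array}\right.\]
In either case (a) holds. Clauses (b) and (c) hold because $p,p'\in M_\delta$
and $q_j\equiv_{N_j}p_j$. Clause (d) follows from anchoring, since $p_i\in Z$ for
$i<j$, and the members of $Y$ and their negatives are in $N$. This completes the
induction.

It remains to verify \ref{skew}$(\beta)$. Let $i<j<\mu$. By (a) and (c),
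\[u_i(p_j)\leq f_i(p_j)=f_i(q_j).\]
For the other direction, let $\varepsilon>0$ and take $u'$ as in (d). Since
$u'\in N$ and $q_i\equiv_N p_i$,
\[u_j(p_i)-\varepsilon<u'(p_i)=u'(q_i)\leq f_j(q_i).\]
Hence $u_j(p_i)\leq f_j(q_i)$, and the theorem is proved. \QED

\section{Spread of squares}
In this section we apply Theorem \ref{main} to $E=C(K)$ and obtain the
inequalities announced in the introduction.

\begin{theorem}
\label{square}
Let $\mu$ be a regular uncountable cardinal and let $K$ be a compact space with
$w(K)\geq\mu^{++}$. Then there are points $p_i,q_i\in K$ and open sets
$U_i,V_i\subseteq K$ (for $i<\mu$) such that $U_i\cap V_i=\emptyset$ and
\[(p_i,q_i)\in U_j\times V_j\quad\mbox{ if and only if }\quad i=j.\]
Consequently, every infinite compact space $K$ satisfies
\[w(K)\leq s(K\times K)^{++}.\]
\end{theorem}

\Proof Take a skew system of length $\mu$ in $(K,C(K))$. Choose reals $t_i$ with
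$u_i(p_i)>t_i>f_i(q_i)$, and let
\[U_i=\{x\in K:u_i(x)>t_i\},\qquad V_i=\{x\in K:f_i(x)<t_i\}.\]
Then $(p_i,q_i)\in U_i\times V_i$, and the two sets are disjoint since
$u_i\leq f_i$. If $(p_i,q_i)\in U_j\times V_j$, then $u_j(p_i)>f_j(q_i)$, so
$i=j$.

Now let $\kappa=s(K\times K)$. If $w(K)>\kappa^{++}$, the first part with
$\mu=\kappa^+$ gives a discrete subspace of $K\times K$ of size $\kappa^+$, which
is impossible. \QED

\begin{conclusion}
\label{boolean}
Let $\bB$ be an infinite Boolean algebra.
\begin{enumerate}
\item $|\bB|\leq s(\bB\circledast\bB)^{++}\leq\irr(\bB\circledast\bB)^{++}$.
\item If $|\bB|$ is a limit cardinal, then
$s(\bB\circledast\bB)=\irr(\bB\circledast\bB)=|\bB|$.
\item If $n<\omega$ and $\irr(\bB)^{+(n+2)}<|\bB|$, then
$\irr(\bB)^{+n}<s(\bB\circledast\bB)$.
\end{enumerate}
\end{conclusion}

\Proof Clause (1) is Theorem \ref{square} for $K=\Ult(\bB)$, together with
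$s\leq\irr$. The other two clauses follow from it and from
$|\bB\circledast\bB|=|\bB|$. \QED

By the last clause, the two gaps asked about in \cite{RS}, from $\irr(\bB)$ to
$|\bB|$ and from $\irr(\bB)$ to $s(\bB\circledast\bB)$, differ by at most two
cardinals in every algebra.

\begin{conclusion}
If $K$ is compact and $K\times K$ has countable spread, in particular if
$K\times K$ is hereditarily separable, then $w(K)\leq\omega_2$. \QED
\end{conclusion}

\begin{remark}
\label{sharp}
\begin{enumerate}
\item Two successors are needed. By \cite{BK} it is consistent that there is a
compact scattered space $K$ of weight $\omega_2$ with $K^n$ hereditarily
separable for all $n<\omega$.
\item The square is needed. The split interval is compact, has countable spread,
and has weight $2^\omega$.
\item Compactness is needed. A countable dense subspace of the Cantor cube of
weight $2^\omega$ has weight $2^\omega$, while its square is countable.
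\end{enumerate}
\end{remark}

\begin{problem}
\label{pr1}
Does ZFC prove $|\bB|\leq\irr(\bB)^{++}$ for every infinite Boolean algebra
$\bB$?
\end{problem}

By \ref{boolean}(3), a counterexample must satisfy
$\irr(\bB)<s(\bB\circledast\bB)$, as the algebra forced in \cite{RS} does.

\section{When the density is large}
Koszmider \cite[Question 2.5]{K} asks whether a Banach space without uncountable
biorthogonal systems can have density above $\omega_2$. In this section we settle
the corresponding question for almost biorthogonal systems, in the classes of
$C(K)$ spaces and of squares.

Recall that a bounded family $\langle(x_i,\varphi_i):i<\mu\rangle$ in
$X\times X^*$ is {\em an almost biorthogonal system} if, for some $c<1$, we have
$\varphi_i(x_i)=1$ for all $i$ and $|\varphi_i(x_j)|\leq c$ for $i\neq j$. A
bounded family $\langle x_i:i<\mu\rangle$ in $X$ is {\em a $\mu$--polyhedron} if
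no $x_i$ lies in the closed convex hull of the others. We will use the following
result.

\begin{theorem}[see \cite{G}]
\label{KS}
For a Banach space $X$ the following are equivalent:
\begin{enumerate}
\item[(a)] $X$ contains an $\omega_1$--polyhedron,
\item[(b)] $X$ has an uncountable almost biorthogonal system,
\item[(c)] $X$ has an equivalent norm whose dual unit ball is not weak$^*$
separable. \QED
\end{enumerate}
\end{theorem}

\begin{theorem}
\label{banach}
Let $\mu$ be a regular uncountable cardinal.
\begin{enumerate}
\item If $K$ is compact and $\dens(C(K))\geq\mu^{++}$, then $C(K)$ has an almost
biorthogonal system of size $\mu$, with $c=3/5$, whose functionals are measures
supported on three points.
\item If $X$ is a Banach space and $\dens(X)\geq\mu^{++}$, then $X\oplus X$
contains a $\mu$--polyhedron.
\end{enumerate}
\end{theorem}

\Proof 1)\quad We have $w(K)=\dens(C(K))$. Take $p_i,q_i,U_i,V_i$ from Theorem
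\ref{square}. Among any three points of $K$ there is one, say $z$, which differs
from both $p_i$ and $q_i$ for $\mu$ many $i$. Passing to these indices and
removing $z$ from the open sets, we may assume that $z\notin U_i\cup V_i$ for all
$i$.

Choose continuous functions $h_i:K\longrightarrow[-1,1]$ with $h_i(p_i)=1$ and
$h_i(q_i)=-1$, such that $h_i$ is positive only on $U_i$ and negative only on
$V_i$. Then $h_i(z)=0$. If $i\neq j$, then $h_j(p_i)\leq 0$ or $h_j(q_i)\geq 0$,
so
\[-2\leq h_j(p_i)-h_j(q_i)\leq 1.\]
Let $g_i=h_i+1$ and $\varphi_i(g)=\frac15\big(2g(p_i)-2g(q_i)+g(z)\big)$. Then
$\varphi_i(g_i)=1$, and $|\varphi_i(g_j)|\leq 3/5$ for $i\neq j$.
\medskip

\noindent 2)\quad Let $(K,E)$ be the function system of \ref{system}(1)(b). Then
$w(K)=\dens(X)$, so Theorem \ref{main} gives a skew system of length $\mu$. Write
$u_i(p)=p(x_i)+r_i$ and $f_i(p)=p(y_i)+r'_i$. Put $z_i=(x_i,y_i)$, and define
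functionals on $X\oplus X$ by $\varphi_i(x,y)=p_i(x)-q_i(y)$. The definition of a
skew system gives
\[\varphi_i(z_i)>r'_i-r_i\qquad\mbox{and}\qquad
\varphi_i(z_j)\leq r'_j-r_j\quad\mbox{for }j\neq i.\]
Choose a rational $t_i$ strictly between $r'_i-r_i$ and $\varphi_i(z_i)$. Passing
to $\mu$ many indices, we may assume that all $t_i$ equal one number $t$ and that
the $z_i$ are bounded. Now $\varphi_i(z_i)>t>\varphi_i(z_j)$ for all $j\neq i$,
so $\langle z_i:i<\mu\rangle$ is a $\mu$--polyhedron. \QED

\begin{conclusion}
\label{last}
\begin{enumerate}
\item Let $X$ be a Banach space with $\dens(X)>\omega_2$ which is isomorphic to
a $C(K)$ space or to the square of a Banach space. Then $X$ has all three
properties listed in Theorem \ref{KS}.
\item Every infinite compact space $K$ satisfies $w(K)\leq s(C_p(K))^{++}$. In
particular, if $C(K)$ is hereditarily Lindel\"of in the pointwise or in the weak
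topology, then its density is at most $\omega_2$.
\end{enumerate}
\end{conclusion}

\Proof Clause (1) follows from Theorems \ref{KS} and \ref{banach} with
$\mu=\omega_1$. For (2), the functionals in \ref{banach}(1) are continuous on
$C_p(K)$, so the functions $g_i$ form a discrete subspace of $C_p(K)$ of size
$\mu$. If $w(K)>s(C_p(K))^{++}$, this gives a contradiction for
$\mu=s(C_p(K))^+$. \QED

\begin{remark}
The bound $\omega_2$ is again optimal. Let $K$ be the space of
\ref{sharp}(1). Then $C(K)\oplus C(K)$ is the space of continuous functions on
the disjoint union of two copies of $K$. Both $K$ and this union are scattered
and have hereditarily separable finite powers. By \cite[\S4]{K}, the duals of
$C(K)$ and of $C(K)\oplus C(K)$ are therefore hereditarily separable in the
weak$^*$ topology. So these two spaces have density $\omega_2$ and fail
\ref{KS}(c).
\end{remark}

\begin{problem}
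\label{pr2}
Does every $C(K)$ space of density above $\omega_2$ have an uncountable
biorthogonal system?
\end{problem}

\end{document}
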